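\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathsf{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\top}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Two-Letter Additivity Needs an Integer R\'enyi Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimum output entropy of a quantum channel is not additive. Hastings conjectured that additivity returns once a channel is paired with its complex conjugate. The R\'enyi version of this two-letter conjecture was recently proved at the orders $p=2,3,\dots,\infty$. We show that it fails at every other order $p\ge0$, and that no finite number of letters repairs it. For each such $p$ and each $n\ge2$ we construct a real channel whose minimum output entropy is exactly additive on up to $n$ copies and falls short of additivity by an arbitrarily large amount on $n+1$ copies. Above order two, the construction turns the failure of the Hardy--Littlewood majorant property into an additivity violation. Below order two, it uses a coincidence that occurs only around a long cycle of channels. This determines all orders at which the two-letter conjecture holds.
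\end{abstract}

\section{Introduction}

The minimum output R\'enyi entropy $H_p(\Phi)$ measures how pure the output of a quantum channel $\Phi$ can be. Its behavior under tensor products has been studied since \citet{AHW}. At $p=1$ it governs the additivity of the Holevo information and of the entanglement of formation \citep{Shor}. At $p=\infty$ it governs parallel repetition of unentangled quantum proofs.

Entangled inputs can produce purer outputs than product inputs. This was shown by \citet{WH} for large $p$, by \citet{HW} for all $p>1$, by \citet{CHLMW} near $p=0$, and by \citet{Hastings} at $p=1$. Counterexamples are now known at every order \citep{LLNW}. The entropy per use must therefore be defined by a limit over many copies, and one would like to know how many copies are really needed.

The standard counterexamples feed a maximally entangled state into a channel $F$ and its complex conjugate $\bar F$. \citet{Hastings} conjectured that this is all that entanglement can do, in the sense that channels of the form $F\otimes\bar F$ are additive. He called this \emph{two-letter} additivity. He posed it for $p=1$, and it can be asked at any order. The recent preprint \citet{Conj} proves it for integer $p\ge2$ and for $p=\infty$. At integer orders $\Tr\rho^p$ comes from a multilinear form, which the proof uses. We are not aware of a published resolution at any other order. Since the known two-copy violations pay no attention to whether $p$ is an integer, one might expect the restriction to be an artifact of the method.

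We show that the restriction is necessary. Our channels consist of $n+1$ random pieces arranged in a cycle, with neighboring pieces sharing their randomness. An input that runs around the whole cycle gains entropy over every input to a shorter product. The main work is to control all entangled inputs to the shorter products. We do this by bounding, uniformly in the coefficients, linear combinations of the operators that act on the input.

The paper makes three contributions.
\begin{itemize}
\item We disprove two-letter additivity at every order $p\in[0,\infty)\setminus\{2,3,\dots\}$. Together with \citet{Conj}, this decides the question for all $p\in[0,\infty]$.
\item At these orders we rule out $n$-letter additivity for every $n$, even up to an additive constant and even for real channels. The first violation can be placed at any prescribed number $n+1\ge3$ of copies.
\item We identify why integers are special above order two. The obstruction is the classical fact that changing the signs of positive Fourier coefficients can increase an $L_{2p}$ norm when $p$ is not an integer.
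\end{itemize}

\subsection{Notation}
All spaces are complex and finite-dimensional, logarithms are natural, and $[k]=\{1,\dots,k\}$. We write $\|X\|_q$ for the Schatten norm and $\|X\|$ for the operator norm. Inner products are linear in the second argument. The Bell vector is $\Omega=N^{-1/2}\sum_u e_u\otimes e_u\in\C^N\otimes\C^N$, and $\Omega\Omega^*$ is the Bell projector. A tensor factor $\C^N$ of an input space is called a \emph{leg}.

Asymptotic statements refer to a parameter $k\to\infty$. The constants in $\lesssim$ and the rates in $o(\cdot)$ may depend on everything fixed before $k$, but never on the input state. ``With high probability'' means with probability tending to one.

\section{Two-letter and finite-letter additivity}

For a state $\rho$ let $H_p(\rho)=(1-p)^{-1}\log\Tr\rho^p$, with the usual limits at $p=0,1,\infty$. This quantity is nonincreasing in $p$. It is also quasi-concave: the entropy of a mixture is at least the smallest entropy of its components. For a channel $\Phi$ put
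\[
H_p(\Phi)=\min_\rho H_p(\Phi(\rho)),\qquad H_p^{\rm reg}(\Phi)=\inf_{m\ge1}\frac1mH_p(\Phi^{\otimes m}).
\]
By quasi-concavity, pure inputs suffice in the minimum. A channel is \emph{real} if it has real Kraus operators, so that $\bar\Phi=\Phi$. Its inputs are still allowed to be complex.

\begin{theorem}\label{main}
Let $p\in[0,\infty)\setminus\{2,3,\dots\}$, let $n\ge2$ be an integer, and let $R>0$. There is a real channel $\Phi$ such that
\[
H_p(\Phi^{\otimes m})=mH_p(\Phi)\quad\text{for } m=1,\dots,n,
\qquad
H_p(\Phi^{\otimes(n+1)})\le(n+1)H_p(\Phi)-R.
\]
\end{theorem}

We treat $p<2$ in Section~\ref{small} and non-integer $p>2$ in Section~\ref{large}. The constructions differ, but both rest on the two tools of Section~\ref{tools}.

\subsection{Recent progress on additivity}

Two-copy violations are by now well understood. There are constructive examples \citep{SG}, examples that violate additivity at all orders at once \citep{ZZCW}, and examples with arbitrarily large gaps \citep{Wang,ZCW}. \citet{CY} obtained a violation for the regularized entropy in an infinite-dimensional commuting-operator setting. These results compare a pair of channels with its two members. They do not say whether further copies help after a channel has been paired with its conjugate.

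Earlier work on many copies was consistent with a negative answer. \citet{Montanaro} bounded the violation for all tensor powers of a random channel. \citet{FN} found products of Bell states to be asymptotically optimal for powers of a random orthogonal channel, among suitable input sequences fixed in advance. For the quantum and private capacities, in contrast, no fixed number of uses suffices \citep{CEMOPS,ES}.

The closest result to ours is the following.

\begin{theorem*}[\citealp{Conj}]
If $p\ge2$ is an integer or $p=\infty$, then $H_p((F\otimes\bar F)^{\otimes m})=mH_p(F\otimes\bar F)$ for every channel $F$ and every $m\ge1$.
\end{theorem*}

We use it only for the implication (a)$\Rightarrow$(b) below.

\begin{corollary}\label{dichotomy}
For $p\in[0,\infty]$ the following are equivalent.
\begin{itemize}
\item[(a)] $p\in\{2,3,\dots\}\cup\{\infty\}$.
\item[(b)] $H_p^{\rm reg}(F\otimes\bar F)=H_p(F\otimes\bar F)$ for every channel $F$.
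\item[(c)] There are $m\ge1$ and $C<\infty$ such that, for every channel $F$,
\[
H_p^{\rm reg}(F\otimes\bar F)\ge\frac1mH_p\big((F\otimes\bar F)^{\otimes m}\big)-C.
\]
\end{itemize}
\end{corollary}

\begin{proof}
Clearly (b) implies (c). Suppose that (a) fails, and let $F$ be the channel of Theorem~\ref{main} with $n=2m$. The right side of (c) equals $2H_p(F)-C$. The left side is at most $2H_p(F)-2R/(2m+1)$. So (c) fails for large $R$.
\end{proof}

\subsection{Cycles of random channels}\label{tools}

From now on $L=n+1\ge3$, and indices $j$ lie in $\Z_L$. We begin with a deterministic reduction.

\begin{lemma}\label{cycle}
Let $A_1,\dots,A_L$ be real channels with common input and output spaces. Suppose that for some number $h$,
\begin{align}
H_p(A_{j_1}\otimes\dots\otimes A_{j_m})&\ge mh\qquad\text{for all } 1\le m<L \text{ and all } j_1,\dots,j_m,\label{short}\\
H_p(A_1\otimes\dots\otimes A_L)&\le Lh-R-L\log2.\label{full}
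\end{align}
Then the conclusion of Theorem~\ref{main} holds.
\end{lemma}

\begin{proof}
By \eqref{full} we have $h>0$, so $D=\lfloor e^h\rfloor$ satisfies $h-\log2\le\log D\le h$. By \eqref{short}, $D$ is at most the output dimension. Let $A_*$ be the channel that always outputs the maximally mixed state on the first $D$ coordinates. Let $\Phi$ measure an additional input register in the standard basis and, according to the outcome, apply one of $A_1,\dots,A_L,A_*$. This channel is real.

Every output of $\Phi^{\otimes m}$ is a mixture of outputs of $m$-fold products of these channels, and each product can be selected. Hence $H_p(\Phi^{\otimes m})$ is the least minimum output entropy of such a product. Each factor $A_*$ contributes exactly $\log D$. So \eqref{short} gives $H_p(\Phi^{\otimes m})=m\log D$ for $m<L$, and \eqref{full} gives $H_p(\Phi^{\otimes L})\le L\log D-R$.
\end{proof}

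The channels $A_j$ are built from the following random matrices. Fix an integer $r\ge1$ and put $N=2k^{2r+1}$. Let $\mathcal Y$ be a set of \emph{labels} with $|\mathcal Y|\lesssim k$, and let $(O_y)_{y\in\mathcal Y}$ be independent and Haar distributed on $SO(N)$. Since $-I\in SO(N)$, and by Schur orthogonality,
\begin{equation}\label{moments}
\E O_y=0,\qquad \E (O_y)_{uv}(O_y)_{u'v'}=\frac{\delta_{uu'}\delta_{vv'}}N,\qquad \E\, O_y\otimes O_y=\Omega\Omega^*.
\end{equation}

\begin{definition}
Let $J\subset\mathcal Y$. A random matrix is \emph{$J$-degenerate} if it is a function of $(O_y)_{y\in J}$ and its integral over any single $O_y$ with $y\in J$ vanishes identically.
\end{definition}

We give $SO(N)^{\mathcal Y}$ the metric $(\sum_y\|O_y-O_y'\|_2^2)^{1/2}$.

\begin{proposition}\label{uniform}
Let $(Y_\tau)_{\tau\in\mathcal T}$, with $|\mathcal T|\lesssim k^r$, be random square matrices of a common size at most $N^r$. Suppose that each $Y_\tau$ is $J(\tau)$-degenerate with $|J(\tau)|\le r$, and that it is bounded and Lipschitz in operator norm with constants $\lesssim1$. Suppose that no set equals $J(\tau)$ for more than $M\ge1$ values of $\tau$. Then with high probability
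\[
\Big\|\sum_\tau c_\tau Y_\tau\Big\|\lesssim\sqrt M\,(\log k)^{r/2}\,\|c\|_2\qquad\text{simultaneously for all } c\in\C^{\mathcal T}.
\]
\end{proposition}

The proof is in Appendix~\ref{pf-uniform}. The number $M$ is allowed to grow with $k$.

\begin{remark}
In our applications, $Y_\tau$ is a signed sum of boundedly many partial averages of a product of at most $r$ factors. Each factor is some $O_y$ or $O_y^\T$ acting on one leg. The boundedness and Lipschitz assumptions are then automatic.
\end{remark}

\begin{remark}
Uniformity in $c$ is what allows the input state to depend on the matrices $O_y$. We apply the proposition to a number of families that does not depend on $k$, so with high probability all its conclusions hold together.
\end{remark}

\section{Small-order case}\label{small}

Let $0\le p<2$. Fix an integer $s$, and take $r=2sL$ and $\mathcal Y=[s]\times\Z_L\times[k]$. For $a\in[s]$ and $j\in\Z_L$ we define a channel $B_{a,j}$, called a \emph{block}. Its input consists of a left leg and a right leg. Let $K_\alpha$ run through the $2k$ orthogonal matrices
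\[
O_{a,j,i}^\T\otimes I\quad\text{and}\quad I\otimes O_{a,j+1,i},\qquad i\in[k].
\]
The block applies the isometry $\psi\mapsto(2k)^{-1/2}\sum_\alpha e_\alpha\otimes K_\alpha\psi$ and keeps the factor $\C^{2k}$.

For a product of $\mu$ blocks, $\alpha$ denotes a tuple with one entry for each block, and $K_\alpha$ denotes the corresponding tensor product. The output on a unit vector $\psi$ is the Gram matrix
\begin{equation}\label{gram}
\rho_{\alpha\beta}=(2k)^{-\mu}\langle K_\beta\psi,K_\alpha\psi\rangle.
\end{equation}
Each entry of $\alpha$ acts on one leg and uses one label.

A complete cycle of blocks loses a fixed fraction of its rank.

\begin{lemma}\label{collision}
For every $a$ and every realization of the matrices,
\[
H_0(B_{a,1}\otimes\dots\otimes B_{a,L})\le L\log(2k)-2^{-L}.
\]
\end{lemma}

\begin{proof}
For each $j$, place $\Omega$ on the right leg of $B_{a,j}$ and the left leg of $B_{a,j+1}$. We have $(O\otimes I)\Omega=(I\otimes O^\T)\Omega$. So each of the $k^L$ tuples that act only on right legs gives the same vector $K_\alpha\psi$ as a tuple that acts only on left legs. The rank of \eqref{gram} is therefore at most $(2k)^L-k^L=(2k)^L(1-2^{-L})$.
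\end{proof}

Without a complete cycle, no input does appreciably better than the maximally mixed output.

\begin{proposition}\label{nocycle}
Fix a list of $\mu\le sL$ blocks, with repetitions allowed. Suppose that for every $a$ there is a $j$ such that $B_{a,j}$ is not in the list. Then with high probability the tensor product $\Psi$ of the list satisfies
\[
H_p(\Psi)\ge\mu\log(2k)-o(1).
\]
\end{proposition}

We prove this in Appendix~\ref{pf-nocycle}.

\begin{proof}[Proof of Theorem~\ref{main} for $p<2$]
Choose $s\ge2^L(R+2L)$, and set
\[
A_j=B_{1,j}\otimes\dots\otimes B_{s,j},\qquad h=s\log(2k)-1.
\]
A product of fewer than $L$ of the channels $A_j$ misses some index $j$. For large $k$, Proposition~\ref{nocycle} therefore gives a realization satisfying \eqref{short}. By Lemma~\ref{collision} and $H_p\le H_0$,
\[
H_p(A_1\otimes\dots\otimes A_L)\le sL\log(2k)-s2^{-L}\le Lh-R-L.
\]
This implies \eqref{full}, and Lemma~\ref{cycle} applies.
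\end{proof}

\begin{remark}
The usual Bell-state effect between two equal blocks comes from tuples that repeat a label. These tuples carry weight $O(1/k)$. Their relative contribution to $\Tr\rho^p$ is $O(k^{p-2})$, which is why the argument stops at $p=2$.
\end{remark}

\section{Large-order case}\label{large}

Let $p>2$ be a non-integer, and put $q=2p>4$. In this range the Bell-state effect dominates, as in the random unitary examples of \citet{HW}. We arrange for it to be stronger between two different channels than between two copies of either one.

The ingredient that depends on $p$ is classical. It goes back to \citet{HL} for $q=3$ and to \citet{Boas} for other non-even $q$, and the unbounded form is in \citet{Bachelis}. A proof of the version we need is in Appendix~\ref{pf-majorant}.

\begin{lemma}\label{majorant}
For every $\Gamma\ge1$ there are a finite abelian group $G$, a probability vector $(c_g)_{g\in G}$ and signs $(\varepsilon_g)_{g\in G}$ such that
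\[
\sum_{\chi}\Big|\sum_g\varepsilon_gc_g\chi(g)\Big|^q\ \ge\ \Gamma^q\sum_\chi\Big|\sum_gc_g\chi(g)\Big|^q,
\]
where $\chi$ runs over the characters of $G$.
\end{lemma}

Fix such data. Put $\varepsilon_g^+=1$ and $\varepsilon_g^-=\varepsilon_g$, and take $r=2L$ and $\mathcal Y=\Z_L\times G\times[k]$. The channel $F_j^\pm$ has one input leg. It applies the map
\begin{equation}\label{iso}
\psi\longmapsto\frac1{\sqrt{k|G|}}\sum_{g,x\in G}\ \sum_{i\in[k]}\varepsilon^\pm_g\sqrt{c_g}\;(e_{x+g}\otimes e_i)\otimes(e_x\otimes O_{j,g,i}\psi)
\end{equation}
and traces out the second bracket. The vectors $e_{x+g}\otimes e_i\otimes e_x$ are orthonormal, so \eqref{iso} is a real isometry.

Let $\lambda_g$ be the permutation matrix $e_x\mapsto e_{x+g}$, and define
\[
S_{=}=\frac1{|G|}\sum_gc_g\,\lambda_g\otimes\lambda_g,\qquad
S_{\ne}=\frac1{|G|}\sum_g\varepsilon_gc_g\,\lambda_g\otimes\lambda_g,\qquad b=\|S_{\ne}\|_q>0.
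\]
The matrices $\lambda_g\otimes\lambda_g$ are diagonal in the Fourier basis, where each character of $G$ occurs $|G|$ times. Lemma~\ref{majorant} therefore gives
\begin{equation}\label{gap}
\|S_{=}\|_q\le b/\Gamma.
\end{equation}

Consider a product $\Psi=\bigotimes_{\ell=1}^{2m}F_{j_\ell}^{\sigma_\ell}$ with $m\le L$. Write the image of $\psi$ under the product of the isometries as a matrix $Z(\psi)$, with rows indexed by the output and columns by the environment. The output state is $Z(\psi)Z(\psi)^*$, so
\begin{equation}\label{HZ}
H_p(\Psi)=-\frac q{p-1}\log\max_{\|\psi\|=1}\|Z(\psi)\|_q.
\end{equation}

Call a perfect matching $\pi$ of the $2m$ legs \emph{admissible} if $j_\ell=j_{\ell'}$ for each of its pairs $\{\ell,\ell'\}$. We attach three objects to it:
\begin{itemize}
\item $\Pi_\pi$ is the tensor product of the Bell projectors on the pairs;
\item $u_\pi\in\C^{[k]^{2m}}$ is the indicator of the tuples that are constant on each pair, normalized to unit length;
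\item $S_\pi$ is the tensor product, over the pairs, of $S_{=}$ if $\sigma_\ell=\sigma_{\ell'}$ and of $S_{\ne}$ otherwise.
\end{itemize}

\begin{proposition}\label{matchings}
With high probability,
\[
\sup_{\|\psi\|=1}\Big\|k^{m/2}Z(\psi)-\sum_{\pi\text{ admissible}}S_\pi\otimes u_\pi(\Pi_\pi\psi)^\T\Big\|_q=o(1).
\]
\end{proposition}

The proof is in Appendix~\ref{pf-matchings}. Sums over pairings also describe the limits in \citet{FN}. Here the approximation holds for all inputs at once.

\begin{proof}[Proof of Theorem~\ref{main} for non-integer $p>2$]
Choose $\Gamma$ so large that
\[
\theta=\frac q{p-1}\log\frac{\Gamma}{2(2L)!}\ \ge\ R+L\log2+1.
\]
Set
\[
A_j=F_j^-\otimes F_{j+1}^+,\qquad h_0=-\frac q{p-1}\log\frac b{\sqrt k},\qquad h=h_0+\frac\theta L.
\]

Consider a product of $m$ of the channels $A_j$, with $1\le m<L$. There is a $j$ such that $A_{j-1}$ occurs and $A_j$ does not. Then $F_j^+$ occurs and $F_j^-$ does not. Hence every admissible matching contains a pair with equal signs, and \eqref{gap} gives $\|S_\pi\|_q\le b^m/\Gamma$. The matrix $u_\pi(\Pi_\pi\psi)^\T$ has rank at most one and norm at most one, and there are at most $(2L)!$ matchings. For large $k$, Proposition~\ref{matchings} gives
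\[
\max_{\|\psi\|=1}\|Z(\psi)\|_q\le\frac{2(2L)!}{\Gamma}\Big(\frac b{\sqrt k}\Big)^m.
\]
By \eqref{HZ} the minimum output entropy is at least $mh_0+\theta\ge mh$. This is \eqref{short}.

In $A_1\otimes\dots\otimes A_L$, each $F_j^+$ and each $F_j^-$ occurs once. There is exactly one admissible matching $\pi$, and $\|S_\pi\|_q=b^L$. Take $\psi$ to be the product of the Bell vectors on its pairs. Proposition~\ref{matchings} gives $\|Z(\psi)\|_q=k^{-L/2}(b^L+o(1))$. So the minimum output entropy is at most $Lh_0+o(1)=Lh-\theta+o(1)$. This implies \eqref{full} for large $k$, and Lemma~\ref{cycle} applies.
\end{proof}

\begin{remark}
If $p$ is an integer, expanding $|\cdot|^{2p}$ shows that signs cannot increase the sum in Lemma~\ref{majorant}. Then $\|S_{\ne}\|_q\le\|S_{=}\|_q$, and the cycle gains nothing over pairs of equal channels. This agrees with Corollary~\ref{dichotomy}.
\end{remark}

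\section{Conclusion and discussion}

For real channels, the number of copies needed to reach the regularized minimum output entropy depends sharply on the order. Two copies suffice at $p=2,3,\dots,\infty$. At every other order there is no bound at all, and exact additivity on any given number of copies does not prevent a large violation on the next.

Our channels are random, and their dimensions grow with $n$ and $R$ and depend on $p$. We have not tried to make them small. It would be interesting to know how the largest possible violation in a given dimension decays as $p$ approaches an integer $p\ge2$. Theorem~\ref{main} also leaves room for approximations that use a number of copies depending on the dimension of the channel.

\appendix

\section{Proofs}

\subsection{Proof of Proposition~\ref{uniform}}\label{pf-uniform}

Let $w=\max\{2,r\log N\}$ and $\tn X=(\E\|X\|_w^w)^{1/w}$. For matrices of size at most $N^r$ we have $\|X\|\le\|X\|_w\le e\|X\|$.

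We use two known facts. The first is the martingale inequality of \citet{RX}; see also \citet{HNTW}. If $X,Y$ are random matrices with $\E[Y\mid X]=0$, then
\begin{equation}\label{smooth}
\tn{X+Y}^2\le\tn X^2+(w-1)\tn Y^2.
\end{equation}
The second is concentration of measure \citep[Theorem 5.17]{Meckes}. If $f$ is a real $\Lambda$-Lipschitz function on $SO(N)^{\mathcal Y}$, then
\begin{equation}\label{conc}
\mathsf P(f\ge\E f+t)\le\exp\Big(-\frac{(N-2)t^2}{24\Lambda^2}\Big).
\end{equation}

Number the labels $1,\dots,|\mathcal Y|$, and let $0\le a\le|\mathcal Y|$. Consider random matrices $(X_J)_{J\subset[a]}$ such that $X_J$ does not depend on $O_y$ for $y\in[a]\setminus J$ and has zero integral over $O_y$ for each $y\in J$. The dependence on labels above $a$ is unrestricted. We claim that
\begin{equation}\label{iter}
\tn{\textstyle\sum_JX_J}^2\le\sum_J(w-1)^{|J|}\tn{X_J}^2.
\end{equation}
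This is trivial for $a=0$. For $a\ge1$ put $X=\sum_{J\not\ni a}X_J$ and $Y=\sum_{J\ni a}X_J$. Then $X$ does not depend on $O_a$, and $Y$ has zero integral over $O_a$, so \eqref{smooth} applies. Both sums satisfy the hypothesis with $a-1$ in place of $a$, the second one being indexed by $J\setminus\{a\}$. Induction gives \eqref{iter}.

Fix a unit vector $c$, and let $f_c=\|\sum_\tau c_\tau Y_\tau\|$. Apply \eqref{iter} with $a=|\mathcal Y|$ and $X_J=\sum_{J(\tau)=J}c_\tau Y_\tau$. By the Cauchy--Schwarz inequality, $\tn{X_J}^2\lesssim M\sum_{J(\tau)=J}|c_\tau|^2$. Hence
\[
\E f_c\lesssim\sqrt M\,w^{r/2}\lesssim\sqrt M\,(\log k)^{r/2}.
\]
The Lipschitz constant of $f_c$ is $\lesssim\|c\|_1\lesssim k^{r/2}$. By \eqref{conc}, the probability that $f_c\ge\E f_c+1$ is at most $\exp(-c_0k^{r+1})$ for a constant $c_0>0$.

The unit sphere of $\C^{\mathcal T}$ has a $1/2$-net of size at most $5^{2|\mathcal T|}=\exp(O(k^r))$. So with high probability the bound holds on the whole net. Since $c\mapsto f_c$ is a seminorm, its maximum on the sphere is at most twice its maximum on the net. \qed

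\subsection{Proof of Proposition~\ref{nocycle}}\label{pf-nocycle}

By monotonicity in $p$ we may assume $1<p<2$. Write $Y_{\alpha\beta}=K_\beta^\T K_\alpha$. Call a tuple \emph{generic} if its $\mu$ labels are distinct. The assumption on the list enters only through the next lemma.

\begin{lemma}\label{generic}
If $\alpha\ne\beta$ are generic, then $\|\E Y_{\alpha\beta}\|\le1/N$.
\end{lemma}

\begin{proof}
If some label occurs in only one of the two tuples, then $\E Y_{\alpha\beta}=0$. So assume that both use the same set $S$ of labels.

Regard $K_\alpha\psi$ as a square-integrable vector-valued function of the random matrices. This defines an isometry $\widetilde K_\alpha$, and $\E Y_{\alpha\beta}=\widetilde K_\beta^*\widetilde K_\alpha$. By \eqref{moments}, the functions $\prod_{y\in S}\sqrt N(O_y)_{u_yv_y}$ are orthonormal. Identify their span with $\bigotimes_{y\in S}(\mathrm{row}_y\otimes\mathrm{col}_y)$, where each factor is a copy of $\C^N$. Under this identification, for $\xi\in\C^N$,
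\[
O_y\xi=\sum_{u,v}(O_y)_{uv}\,\xi_v\,e_u\quad\text{becomes}\quad\Omega_{\mathrm{row}_y,\mathrm{leg}}\otimes\xi_{\mathrm{col}_y}.
\]
Likewise $O_y^\T\xi$ becomes $\Omega_{\mathrm{col}_y,\mathrm{leg}}\otimes\xi_{\mathrm{row}_y}$.

So each entry of $\alpha$ determines a pair of factors whose Bell projector fixes the range of $\widetilde K_\alpha$. If the entry uses the label $y$, this pair is $(\mathrm{row}_y,\mathrm{leg})$ for a right leg and $(\mathrm{col}_y,\mathrm{leg})$ for a left leg. The same holds for $\beta$. If two pairs share exactly one factor, the product of their Bell projectors has norm $1/N$. It thus suffices to find a pair of $\alpha$ and a pair of $\beta$ that share exactly one factor. Suppose that there are none.

At every block $x$ with $\alpha_x\ne\beta_x$, the two entries then act on different legs. Indeed, on the same leg they would use different labels, and their pairs would share only that leg.

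Take such a block $x$, a copy of $B_{a,j}$. Suppose first that $\alpha_x$ acts on the right leg, with label $y=(a,j+1,i)$. In $\beta$ the label $y$ acts on a different leg. That leg cannot be a right leg, since the two pairs would then share only $\mathrm{row}_y$. So it is the left leg of a block $x'$, which must be a copy of $B_{a,j+1}$. In particular $x'\ne x$. Since $\alpha$ is generic, $\alpha_{x'}$ does not use $y$. Hence $\alpha_{x'}\ne\beta_{x'}$, and $\alpha_{x'}$ acts on the right leg.

Repeating this step shows that the list contains $B_{a,j},B_{a,j+1},\dots,B_{a,j+L-1}$, contrary to the assumption. If $\alpha_x$ acts on the left leg, the same argument runs in the opposite direction, with $\mathrm{col}_y$ in place of $\mathrm{row}_y$.
\end{proof}

We now compare $Y_{\alpha\beta}$ with its expectation. Let $\E_y$ denote integration over $O_y$. The Hoeffding decomposition is
\[
Y_{\alpha\beta}=\sum_{J\subset\mathcal Y}Y_{\alpha\beta}^J,\qquad
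Y_{\alpha\beta}^J=\prod_{y\in J}(\mathrm{id}-\E_y)\prod_{y\notin J}\E_y\;Y_{\alpha\beta}.
\]
Here $Y^J_{\alpha\beta}$ is $J$-degenerate and $Y^\emptyset_{\alpha\beta}=\E Y_{\alpha\beta}$.

Consider the $2\mu$ entries of $\alpha$ and $\beta$. The term $Y^J_{\alpha\beta}$ vanishes unless every label in $J$ occurs among them and every other label that occurs does so at least twice. For $J\ne\emptyset$ this leaves room for at most $\mu-1$ labels outside $J$. So for each $J\ne\emptyset$, the number of pairs $(\alpha,\beta)$ with a nonvanishing term is $\lesssim k^{\mu-1}$. For $J=\emptyset$ it is $\lesssim k^\mu$.

Apply Proposition~\ref{uniform} to the nonvanishing terms with $J\ne\emptyset$, with $M\lesssim k^{\mu-1}$. Each pair $(\alpha,\beta)$ has at most $4^\mu$ such terms. With high probability, for all coefficients $c$,
\[
\Big\|\sum_{\alpha,\beta}c_{\alpha\beta}(Y_{\alpha\beta}-\E Y_{\alpha\beta})\Big\|^2\lesssim k^{\mu-1}(\log k)^r\,\|c\|_2^2.
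\]
We work on this event. Let $\psi$ be any unit vector, let $\rho$ be its output \eqref{gram}, and put
\[
\tilde\rho_{\alpha\beta}=(2k)^{-\mu}\langle\psi,(\E Y_{\alpha\beta})\psi\rangle.
\]
Taking $c_{\alpha\beta}$ to be the complex conjugate of $(\rho-\tilde\rho)_{\alpha\beta}$ gives the first bound below. The count for $J=\emptyset$ gives the second:
\begin{equation}\label{frob}
\|\rho-\tilde\rho\|_2^2\lesssim k^{-\mu-1}(\log k)^r=o(k^{-\mu}),\qquad\|\tilde\rho\|_2^2\lesssim k^{-\mu}.
\end{equation}

Let $P$ be the coordinate projector onto the generic tuples, and let $Q=I-P$. All diagonal entries of $\rho$ and $\tilde\rho$ equal $(2k)^{-\mu}$. Lemma~\ref{generic} gives $\|P\tilde\rho P\|_2^2\le(2k)^{-\mu}+N^{-2}$. The fraction of tuples that are not generic is at most $\mu^2/k$. Together with \eqref{frob},
\[
\|P\rho P\|_2^2\le(1+o(1))(2k)^{-\mu},\qquad\|Q\rho Q\|_2^2\lesssim k^{-\mu},\qquad\Tr Q\rho Q\le\mu^2/k.
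\]
For $X\succeq0$, H\"older's inequality gives $\Tr X^p\le(\Tr X)^{2-p}(\Tr X^2)^{p-1}$. Therefore
\[
\|P\rho P\|_p^p\le(1+o(1))(2k)^{-\mu(p-1)},\qquad\|Q\rho Q\|_p^p\lesssim k^{p-2}\,k^{-\mu(p-1)}.
\]
Finally, $\rho=\rho^{1/2}P\rho^{1/2}+\rho^{1/2}Q\rho^{1/2}$, and these two summands have the same nonzero eigenvalues as $P\rho P$ and $Q\rho Q$. Since $p<2$, the triangle inequality yields
\[
\|\rho\|_p\le(1+o(1))(2k)^{-\mu(p-1)/p}
\]
uniformly in $\psi$. This is the claimed bound on $H_p$. \qed

\subsection{Proof of Lemma~\ref{majorant}}\label{pf-majorant}

Let $t=\lceil p\rceil+1$. Since $p$ is not an integer, exactly one of $p,p-1,\dots,p-t+1$ is negative and none is zero. Thus $\binom pt<0$.

Let $G_0=\Z_{t+2}^t$, and let $\chi$ be a uniformly random character. Its values $z_1,\dots,z_t$ at the standard generators are independent uniform $(t+2)$-th roots of unity. For $\sigma=\pm1$ put
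\[
f_\sigma=z_1+\dots+z_t+\sigma z_1\cdots z_t.
\]
For $0<\delta<1/(t+1)$, the binomial series gives
\[
\E|1+\delta f_\sigma|^{2p}=\sum_{u,v\ge0}\binom pu\binom pv\delta^{u+v}\,\E f_\sigma^u\bar f_\sigma^v.
\]

Expand $f_\sigma^u\bar f_\sigma^v$ for $u+v\le t+1$. Suppose that a term takes the summand $z_i$ exactly $n_i$ times from $f_\sigma^u$ and $n_i'$ times from $\bar f_\sigma^v$, and takes the last summand $a$ and $a'$ times respectively. The exponent of $z_i$ is $n_i-n_i'+a-a'$, which has absolute value at most $t+1$. So the term has nonzero expectation only if all these exponents are zero.

The term depends on $\sigma$ only if $a-a'$ is odd. A nonzero expectation then forces $a+a'\ge1$ and $n_i+n_i'\ge1$ for every $i$. Since $u+v\le t+1$, either $a=1$ and all $n_i'=1$, or $a'=1$ and all $n_i=1$, with the remaining counts zero. Each case arises in $t!$ ways. Consequently
\[
\E|1+\delta f_{-1}|^{2p}-\E|1+\delta f_{+1}|^{2p}=-4p\binom pt\,t!\,\delta^{t+1}+O(\delta^{t+2}),
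\]
which is positive for small $\delta$.

After division by $1+(t+1)\delta$, the coefficients of $1+\delta f_{+1}$ form a probability vector on $G_0$. This proves the lemma for some $\Gamma_0>1$. On $G_0^d$, product weights and product signs raise both sums to the power $d$. Choose $d$ with $\Gamma_0^d\ge\Gamma$. \qed

\subsection{Proof of Proposition~\ref{matchings}}\label{pf-matchings}

By \eqref{iso}, after reordering tensor factors,
\begin{equation}\label{Zsum}
Z(\psi)=k^{-m}\sum_{\mathbf g\in G^{2m}}\Big(\bigotimes_{\ell=1}^{2m}\varepsilon^{\sigma_\ell}_{g_\ell}\sqrt{\frac{c_{g_\ell}}{|G|}}\;\lambda_{g_\ell}\Big)\otimes W_{\mathbf g}(\psi).
\end{equation}
Here $W_{\mathbf g}(\psi)$ is the matrix whose row $\mathbf i\in[k]^{2m}$ is the transpose of $\big(\bigotimes_\ell O_{j_\ell,g_\ell,i_\ell}\big)\psi$. We show that for each $\mathbf g$, with high probability and uniformly in unit $\psi$,
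\begin{equation}\label{Wclaim}
\Big\|W_{\mathbf g}(\psi)-k^{m/2}\sum_{\pi}u_\pi(\Pi_\pi\psi)^\T\Big\|_q=o(k^{m/2}),
\end{equation}
where $\pi$ runs over the admissible matchings on whose pairs $\mathbf g$ is constant. This suffices. The number of tuples $\mathbf g$ does not depend on $k$, and for a fixed $\pi$, summing the bracket in \eqref{Zsum} over the tuples $\mathbf g$ that are constant on its pairs gives $S_\pi$.

Fix $\mathbf g$. A row $\mathbf i$ induces a partition $\mathcal P$ of the legs, in which two legs lie in the same class if their labels $(j_\ell,g_\ell,i_\ell)$ are equal. For a class $B$ with label $y$, write
\[
O_y^{\otimes B}=\E O_y^{\otimes B}+\big(O_y^{\otimes B}-\E O_y^{\otimes B}\big).
\]
Call the first summand \emph{averaged} and the second \emph{centered}. The averaged summand does not depend on $y$, has norm at most one, and vanishes if $|B|=1$.

Expanding in this way writes $W_{\mathbf g}(\psi)$ as a sum of boundedly many matrices $X$. There is one for each partition $\mathcal P$ and each choice of summand in every class, and $X$ is supported on the rows that induce $\mathcal P$. Let $u$ and $v$ be the numbers of centered and averaged classes. We may assume that every averaged class has at least two legs, so that $u+2v\le2m$.

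\emph{Terms with $u\ge1$.} A row in the support of $X$ has the form $(Y\psi)^\T$, where $Y$ depends only on the $u$ distinct labels of the centered classes. It is degenerate with respect to the set of these labels. There are at most $k^u$ such operators $Y$, and at most $u!$ of them share the same set.

Let $X'$ have one row $(Y\psi)^\T$ for each of these operators. By Proposition~\ref{uniform}, with high probability and for all unit $\psi$,
\[
\|X'\|=\sup_{\|c\|_2=1}\Big\|\sum_Yc_YY\psi\Big\|\lesssim(\log k)^{r/2}.
\]
Since $X'$ has rank at most $k^u$, it follows that $\|X'\|_q\lesssim k^{u/q}(\log k)^{r/2}$. Up to zero rows and their order, $X$ is obtained by deleting rows from $k^v$ stacked copies of $X'$. Thus $X^*X\preceq k^vX'^*X'$, and
\[
\|X\|_q\lesssim k^{v/2+u/q}(\log k)^{r/2}\le k^{m/2-u(1/4-1/q)}(\log k)^{r/2}=o(k^{m/2}),
\]
because $q>4$.

\emph{Terms with $u=0$.} Now $X$ has at most $k^v$ nonzero rows, all equal and of norm at most one. So $\|X\|_q\le k^{v/2}$, which is $o(k^{m/2})$ unless $v=m$.

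If $v=m$, then $\mathcal P$ is one of the matchings $\pi$ in \eqref{Wclaim}. By \eqref{moments}, the common row is $(\Pi_\pi\psi)^\T$. Of the $k^m$ tuples that are constant on the pairs of $\pi$, all but $O(k^{m-1})$ induce exactly $\pi$. Hence
\[
\|X-k^{m/2}u_\pi(\Pi_\pi\psi)^\T\|_q\lesssim k^{(m-1)/2}.
\]
Summing over all terms proves \eqref{Wclaim}. \qed

\end{document}
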